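# Global solutions and splash singularities for thin flux tubes in the plasma-vacuum free boundary problem for the 3D ideal incompressible MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a thin tube of ideal incompressible plasma surrounded by a field-free vacuum in three dimensions. The deformation and the velocity of its axis may be arbitrarily large. For an open and dense set of such data, we prove that a sufficiently thin tube follows a vibrating string, uniformly in time. If the string never meets itself, the solution is global and scatters. Otherwise the interface touches itself in finite time, with no loss of regularity, at a time asymptotic to the first crossing of the string. No Taylor sign condition is assumed, and the data are Gevrey regular around the axis. In two dimensions we obtain large global solutions in Sobolev spaces.

## 1 Introduction

### 1.1 Presentation of the problem

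A magnetic flux tube is a slender body of plasma threaded by its own field. In physics its motion is described by the equations of a string. We justify this description for all time and for motions of any size, and we use it to decide whether a singularity forms.

The plasma fills a moving domain $\Omega(t)\subset\mathbb R^3$. Its velocity $u$, magnetic field $h$ and total pressure $p$ satisfy

$$
\begin{cases}\partial_tu+u\cdot\nabla u-h\cdot\nabla h+\nabla p=0,\\ \partial_th+u\cdot\nabla h-h\cdot\nabla u=0,\\ \operatorname{div}u=\operatorname{div}h=0\end{cases}\qquad\text{in }\Omega(t).\tag{1.1}
$$

The vacuum carries no field. If $N$ is the unit normal of the interface and $V$ its normal speed, then

$$
p=0,\qquad h\cdot N=0,\qquad V=u\cdot N\qquad\text{on }\partial\Omega(t).\tag{1.2}
$$

A straight cylinder with $u=0$, $h=e_1$ is an equilibrium. After a constant is added to $p$, the same equations describe a tube confined by a massless gas.

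Cai [4] proved that in two dimensions small perturbations of a flat layer give global solutions of (1.1)–(1.2). That paper leaves the three-dimensional case open and points out that even local solvability is unclear there. We treat three dimensions and large data together, for thin tubes.

### 1.2 Review of the closely related works

Local well-posedness is known under the Taylor sign condition, by Gu and Wang [10] and by Ifrim, Pineau, Tataru and Taylor [13]. It is also known when the fields on the two sides of the interface are not collinear, by Sun, Wang and Zhang [20]. Neither hypothesis is available here. When both fail, Trakhinin [22] found Hadamard instability for frozen coefficients, and Hao [11] proved linear ill-posedness for a rotating column.

Global solutions near a uniform field go back to Bardos, Sulem and Sulem [2]. See also [3, 12, 23], and Xu [24] for thin slabs with rigid walls. For free boundaries, the closest results are those of Cai and Lei [5] on current-vortex sheets and of Cai [4], both in two dimensions. In all these works the perturbation is small compared with the background field. We know of no earlier global result for (1.1)–(1.2) in which two large Alfvén waves collide.

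Splash singularities for the Euler equations were constructed by Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [6] and by Coutand and Shkoller [7], from data close to the singular configuration. Luo and Yang [14] study self-intersection for MHD with surface tension. Formal thin tube models, in more elaborate physical settings, are due to Roberts and Webb [17] and Spruit [19].

### 1.3 Field-line coordinates and Elsässer variables

Let $D$ be the unit disc and $S=\mathbb R\times D$, with points $y=(s,z)$. We label the particles by a map $X(t,\cdot):\overline S\to\overline{\Omega(t)}$ such that

$$X_t=u\circ X,\qquad X_s=h\circ X.$$

Thus $z$ labels a field line, and $s$ is the Alfvén travel time along it. With $\Box=\partial_t^2-\partial_s^2$ and $q=p\circ X$, the problem becomes

$$
\Box X=-G,\quad G=(\nabla X)^{-T}\nabla q,\quad \det\nabla X=1\ \text{ in }S,\qquad q=0\ \text{ on }\partial S.\tag{1.3}
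$$

Conversely, a solution of (1.3) gives a solution of (1.1)–(1.2) as long as $X(t,\cdot)$ is an embedding. The Elsässer variables are $Z_\pm=X_t\pm X_s$. The data $(X,X_t)|_{t=0}=(X^0,V^0)$ must satisfy

$$
\det\nabla X^0=1,\qquad \operatorname{cof}\nabla X^0:\nabla V^0=0.\tag{1.4}
$$

We use units in which the tube has width of order one and bends on the scale $1/\delta$. Put $(T,\Sigma)=(\delta t,\delta s)$ and $\partial_\pm=\partial_T\pm\partial_\Sigma$.

A *string* is a smooth solution $\gamma:[0,\infty)\times\mathbb R\to\mathbb R^3$ of $\partial_+\partial_-\gamma=0$ such that, for some $R$,

$$\gamma_\Sigma=e_1,\qquad\gamma_T=0\qquad\text{for }T=0,\ |\Sigma|\ge R.$$

It is *regular* if $n:=\gamma_\Sigma$ never vanishes.

The cross-section is an ellipse, described by a $3\times2$ matrix $M=(M_1,M_2)$. With $F=(n,M_1,M_2)$, it solves

$$
\partial_+\partial_-M_1=\lambda\,M_2\times n,\qquad \partial_+\partial_-M_2=\lambda\,n\times M_1,\qquad\det F=1,\tag{1.5}
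$$

where $\lambda$ is a Lagrange multiplier. We allow any smooth data with $\det F=1$ and $\partial_T\det F=0$, such that $M_T=M_\Sigma=0$ for $|\Sigma|\ge R$. Circular cross-sections are an example. Lemma 2.1 shows that (1.5) always has a global solution.

Let $\varrho(x)$ be the analytic solution of $\varrho^2+\frac23x\varrho^3=1$ with $\varrho(0)=1$. Put $c_j=\det(\partial_\Sigma M_j,M_1,M_2)$. The model tube is

$$
\bar X(t,s,z)=\delta^{-1}\gamma+\varrho(\delta\,c\cdot z)\,Mz,\tag{1.6}
$$

where $\gamma,M,c$ are evaluated at $(\delta t,\delta s)$. The factor $\varrho=1+O(\delta)$ makes $\det\nabla\bar X=1$ exactly, so the data of $\bar X$ satisfy (1.4).

### 1.4 Main theorems

Fix an integer $m\ge3$. For a function $w$ on $S$, set

$$
|w|_s=\|w\|_{H^m((s-1,s+1)\times D)},\qquad\|w\|_\infty=\sup_s|w|_s,\qquad\|w\|_1=\int_{\mathbb R}|w|_s\,ds.
$$

Let $\Theta=z_1\partial_{z_2}-z_2\partial_{z_1}$. Write $\xi=X-\bar X$ and $w_\pm=(\partial_t\pm\partial_s)\xi$, with initial values $\xi^0,w^0_\pm$. Given $1\le\sigma<2$ and $\tau_*>0$, the distance from the data to those of the model tube is

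$$
\epsilon=\sum_{j\ge0}\frac{\tau_*^j}{j!^\sigma}\Big(\|\Theta^j\xi^0\|_\infty+\sum_\pm\int(1+\delta|s|)^4\,|\Theta^jw^0_\pm|_s\,ds\Big).\tag{1.7}
$$

**Theorem 1.1.** *Let $\gamma$ be any regular string, with any cross-section data as above. There are $\delta_0,\epsilon_0,C>0$, depending only on these data and on $m,\sigma,\tau_*$, with the following property. If $\delta\le\delta_0$, the data satisfy (1.4), and $\epsilon\le\epsilon_0\delta^{\sigma/2}$, then (1.3) has a global solution. For all $t\ge0$,*

$$
\|\xi(t)\|_\infty+\sum_\pm\|w_\pm(t)\|_1\le C(\epsilon+\delta),\qquad\|G(t)\|_1\le C\delta(1+\delta t)^{-4}.\tag{1.8}
$$

*The profiles $Z_\pm(t,s\mp t,z)\mp e_1$ converge in $\|\cdot\|_1$ as $t\to\infty$. The solution is unique among those for which $G+\Box\bar X$ lies in the space $Y$ of Section 3. The functions $\xi,w_\pm$, in the norms of (1.8), depend on the data in a Lipschitz manner, uniformly in time.*

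The map $X$ may fail to be injective. The next theorem says exactly when this happens.

**Theorem 1.2.** *In Theorem 1.1, suppose that $\gamma(0,\cdot)$ is injective. Let $T_*\in(0,\infty]$ be the first time at which $\gamma(T,\cdot)$ is not injective. For all sufficiently small $\delta$ the following holds.*

1. *If $T_*=\infty$, then $X(t,\cdot)$ is an embedding for every $t\ge0$. Thus (1.1)–(1.2) has a global classical solution.*
2. *If $T_*<\infty$, there is a time $t_\delta\le T_*/\delta$ such that $X(t,\cdot)$ is an embedding for $t<t_\delta$, while two distinct points of $\partial S$ have the same image at $t_\delta$. The bounds (1.8) persist at that time, so the singularity is a splash. Moreover $\delta t_\delta\to T_*$ as $\delta\to0$.*

**Remark 1.3 (Regular strings are generic).** Let $A=\partial_+\gamma|_{T=0}$ and $B=\partial_-\gamma|_{T=0}$, so that $2n=A(\Sigma+T)-B(\Sigma-T)$. The string is regular if the compact curves $A(\mathbb R)$ and $B(\mathbb R)$ are disjoint, which is an open condition.

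It is also dense. Take a cutoff $\beta\ge0$ which is positive on $[-R,R]$. The curves $A+\beta v$ and $B-\beta v$ meet only if

$$v=\frac{B(\Sigma')-A(\Sigma)}{\beta(\Sigma)+\beta(\Sigma')}$$

for some $\Sigma,\Sigma'$. Such $v$ form a null set in $\mathbb R^3$.

**Remark 1.4 (Both alternatives occur).** If $A^1>0>B^1$, then $n^1>0$ and $T_*=\infty$, whatever the other components are. Any embedded travelling string, knotted or not, also has $T_*=\infty$. On the other hand, running a transversal crossing backward for a short time gives an open set of data with $T_*<\infty$.

**Remark 1.5 (The thin tube limit).** Rescaling space and time by $\delta$ gives a tube of width $\delta$. Its points are $\gamma+\delta Mz+O(\delta\epsilon+\delta^2)$, and

$$u=\gamma_T+O(\epsilon+\delta),\qquad h=\gamma_\Sigma+O(\epsilon+\delta)$$

for all time. There is no bound on the size of $u$ or of $h-e_1$.

**Remark 1.6 (Scope).** To leading order the pressure is $\frac12\delta^2\lambda(1-|z|^2)$, and $\lambda$ has no sign. In view of [11, 22] we do not expect a Sobolev theory in three dimensions. We do not treat thick tubes, cross-sections far from ellipses, or a nonzero vacuum field.

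In two dimensions no Gevrey regularity is needed. Consider the problem of [4], with $S=\mathbb R\times(-1,0)$, a free surface $z=0$, and a wall $z=-1$ on which $X^2=-1$.

**Theorem 1.7.** *Let $\gamma$ be a scalar string with $\gamma_\Sigma>0$ everywhere, and put*

$$\bar X=\big(\delta^{-1}\gamma,\ -1+(1+z)/\gamma_\Sigma\big).$$

*There are $\delta_0,\epsilon_0,C>0$ with the following property. Suppose that $\delta\le\delta_0$, that the data satisfy (1.4), that $X^0\cdot e_2=-1$ and $V^0\cdot e_2=0$ on the wall, and that*

$$\epsilon:=\|\xi^0\|_\infty+\|w^0_+\|_1+\|w^0_-\|_1\le\epsilon_0.$$

*Then the problem has a global classical solution, and the first bound in (1.8) holds.*

### 1.5 Main ideas

The pressure vanishes on the boundary of a thin body, so it is small inside, even when the velocity and the field are large. The axis therefore obeys a linear equation. The cross-section still moves nonlinearly, but in a moving frame (1.5) is a wave map into $SL_2(\mathbb R)$ with linear lower-order terms. The argument of Gu [9] then gives global existence. Elliptical sections are suggested by the affine motions of a fluid body, for which see Sideris [18].

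To control the error, we determine $G$ from a first-order elliptic system that is polynomial in $\nabla X$. The only loss of a derivative comes from the boundary term $\Theta X\cdot G$. The wave equation supplies two time integrations, and a decreasing Gevrey radius, in the spirit of [15, 16], converts them into the missing derivative. Semilinear formulations of MHD in Lagrangian coordinates without a boundary appear in [8, 25].

The null structure is the one used in [2, 4, 5]. The large waves couple to the error with strength $\delta$ over a length $1/\delta$, so their total effect is not small. We absorb it with an $L^1$ version of Alinhac's ghost weight [1]. This weight varies slowly and therefore almost commutes with the pressure operator.

Section 2 constructs the model tube and derives the error equation. Section 3 introduces the weights. Sections 4 and 5 estimate the pressure and the plasma and prove Theorem 1.1. Sections 6 and 7 prove Theorems 1.2 and 1.7.

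## 2 Equations for the tube, null condition and the ansatz

### 2.1 Evolution of the cross-section

**Lemma 2.1.** *System (1.5) has a global smooth solution. The derivative $\partial_\pm F$ is supported in $|\Sigma\pm T|\le R$. Moreover $F$, $F^{-1}$, $\lambda$ and all their derivatives are bounded.*

*Proof.* Set

$$
\lambda=-\frac{\det''(F)[\partial_+F,\partial_-F]}{|n\times M_1|^2+|n\times M_2|^2}.\tag{2.1}
$$

The first two equations of (1.5) then form a semilinear wave system for $M$. Its solutions satisfy $\partial_+\partial_-\det F=0$, and hence $\det F=1$. The denominator in (2.1) is therefore at least $2|n|$. So the solution continues in any backward light cone as long as $M$ and its first derivatives stay bounded there.

Choose a smooth rotation $O(T,\Sigma)$ whose first column is $n/|n|$. Write

$$
M=O\,\operatorname{diag}(1,|n|^{-1/2},|n|^{-1/2})\begin{pmatrix}\alpha\\ P\end{pmatrix},\qquad \alpha\in\mathbb R^{1\times2},\quad P\in\mathbb R^{2\times2}.
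$$

Then $\det P=\det F=1$, and (1.5) reads

$$
\partial_+\partial_-\alpha=\ell_1,\qquad\partial_+\partial_-P=\lambda|n|\operatorname{cof}P+\ell_2.
$$

Here $\ell_1,\ell_2$ are linear in $\alpha,P$ and their first derivatives, with given smooth coefficients.

Since $\operatorname{cof}P:\partial_\pm P=\partial_\pm\det P=0$, the multiplier drops out of

$$\partial_\mp|\partial_\pm P|^2=2\,\ell_2:\partial_\pm P.$$

Integration along characteristics and Gronwall's inequality bound $\alpha,P$ and their first derivatives in every backward cone. This proves global existence.

On a line $\Sigma+T=\text{const}$ with $|\Sigma+T|\ge R$ we have $\partial_+n=0$. By (2.1), $\partial_+M$ solves a linear homogeneous ODE along that line. It vanishes initially, so it vanishes identically. The argument for $\partial_-M$ is the same.

For $T\ge R$, the matrix $F$ is constant outside the two strips and is a travelling wave in each of them. This gives the uniform bounds. ∎

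### 2.2 The approximate solution

We write $f=\mathcal O(\delta^\ell)$ if $f$ is holomorphic in $z\in\mathbb C^2$, $|z|<3$, and each of its derivatives in $(t,s)$, including $f$ itself, is $O(\delta^\ell)$ there. Rotate $z$ by complex angles of modulus at most $1/2$. Cauchy's estimate then gives

$$
|\partial_y^\alpha\Theta^kf|\le C_\alpha\,\delta^\ell\,2^kk!\qquad\text{on }S.\tag{2.2}
$$

Put $L=R/\delta$, $\bar Z_\pm=\bar X_t\pm\bar X_s$ and $\bar G=-\Box\bar X$.

**Lemma 2.2.** *For small $\delta$ the following hold.*

1. *$\det\nabla\bar X=1$ and $\nabla\bar X=F+\mathcal O(\delta)$.*
2. *$\nabla\bar Z_\pm=\mathcal O(\delta)$, and $\bar Z_\pm=\pm e_1$ for $|s\pm t|\ge L$.*
3. *$\bar G=\mathcal O(\delta^2)$ is supported in $t+|s|\le L$, and*

$$(\nabla\bar X)^T\bar G=-\delta^2\lambda\,(0,z_1,z_2)+\mathcal O(\delta^3).$$

*Proof.* Put $x=\delta\,c\cdot z$. The map $\delta^{-1}\gamma+Mz$ has Jacobian $1+x$, and $\bar X$ is its composition with $(s,z)\mapsto(s,\varrho z)$. Hence

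$$\det\nabla\bar X=(1+x\varrho)\,\varrho\,(x\varrho)'.$$

Differentiating $(x\varrho)^2+\frac23(x\varrho)^3=x^2$ shows that this equals $1$.

Next, $\bar X=\delta^{-1}\gamma+Mz+\delta E$. Here $E$ is a bounded function of $z$, $F$ and $F_\Sigma$, holomorphic in $z$. Each derivative in $t$ or $s$ produces a factor $\delta$. The size and support statements follow from Lemma 2.1.

Finally, (1.5) says that $F^T(\partial_+\partial_-M)z=\lambda\,(0,z_1,z_2)$, which gives the last formula. ∎

### 2.3 The pressure and the null condition

Define

$$
\mathcal D_XG=\operatorname{cof}\nabla X:\nabla G,\qquad\mathcal Q_X(V,W)=\det{}''(\nabla X)[\nabla V,\nabla W].
$$

The form $\mathcal Q$ is linear in each of $X,V,W$. The chain rule gives

$$
\Box\det\nabla X=\mathcal D_X\Box X+\mathcal Q_X(Z_+,Z_-).\tag{2.3}
$$

The last term couples only waves that travel in opposite directions. This is the null condition.

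Introduce an auxiliary scalar $\pi$, and let $\langle\pi\rangle(s)$ be its mean over $D$. Set

$$
\mathcal E_X(G,\pi)=\Big(\mathcal D_XG,\ \ \sum_i\nabla G^i\times\nabla X^i+\nabla\pi+\langle\pi\rangle e_1,\ \ X_s\cdot G,\ \ \Theta X\cdot G\Big).
$$

An equation $\mathcal E_X(G,\pi)=f=(f_1,f_2,f_3,f_4)$ means equality in $S$ for the first two entries, and equality on $\partial S$ for the last two. In $|f|_s$ we measure $f_1,f_2$ in $H^{m-1}$ and $f_3,f_4$ in $H^m$. Write $\iota f_1=(f_1,0,0,0)$. We shall solve

$$
\Box X=-G,\qquad\mathcal E_X(G,\pi)=\iota\,\mathcal Q_X(Z_+,Z_-).\tag{2.4}
$$

**Lemma 2.3.** *Let $\|\nabla X\|_{H^{m-1}((s-1,s+1)\times D)}$ be bounded in $s$, let $\det\nabla X=1$, and let $(G,\pi)\in H^m(S)$. If the last three entries of $\mathcal E_X(G,\pi)$ vanish, then $\pi=0$ and $G=(\nabla X)^{-T}\nabla q$ with $q\in H^1_0(S)$. If all four entries vanish, then $G=0$.*

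*Proof.* Put $b=(\nabla X)^TG$. Then

$$\operatorname{curl}b+\nabla\pi+\langle\pi\rangle e_1=0,$$

and the tangential part of $b$ vanishes on $\partial S$.

Average the first component over $D$. By Stokes' theorem, $\langle\pi\rangle'+\langle\pi\rangle=0$, so $\langle\pi\rangle=0$. Now take the scalar product with $\nabla\pi$. Since $\int\operatorname{curl}b\cdot\nabla\pi=0$, we get $\pi=0$.

Hence $b=\nabla q$, with $q$ constant on the connected set $\partial S$. We take this constant to be zero. Poincaré's inequality on $D$ gives $q\in H_0^1$.

By Piola's identity, $\mathcal D_XG=\operatorname{div}(\mathsf A\nabla q)$, where $\mathsf A=(\nabla X)^{-1}(\nabla X)^{-T}$ is uniformly positive. If this divergence vanishes, then $q=0$. ∎

By (2.3), a solution of (2.4) satisfies $\Box\det\nabla X=0$. Under (1.4) it therefore has $\det\nabla X=1$, and Lemma 2.3 shows that it solves (1.3). Conversely, a solution of (1.3) solves (2.4) with $\pi=0$.

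### 2.4 Equation for the error

Put $X=\bar X+\xi$, $G=\bar G+g$ and $\mathbf g=(g,\pi)$. Then (2.4) becomes

$$
\Box\xi=-g,\qquad\mathcal E_{\bar X}\mathbf g=\iota\big(\mathcal Q_{\bar X}(w_+,\bar Z_-)+\mathcal Q_{\bar X}(\bar Z_+,w_-)\big)+f,\tag{2.5}
$$

with $f=\mathcal R+\mathcal B\xi+\mathcal N$. The residual, the remaining linear term and the nonlinear term are

$$
\begin{aligned}
\mathcal R&=\iota\,\mathcal Q_{\bar X}(\bar Z_+,\bar Z_-)-\mathcal E_{\bar X}(\bar G,0),\\
\mathcal B\xi&=\Big(\mathcal Q_\xi(\bar Z_+,\bar Z_-)-\mathcal Q_{\bar X}(\xi,\bar G),\ -\sum_i\nabla\bar G^i\times\nabla\xi^i,\ -\xi_s\cdot\bar G,\ -\Theta\xi\cdot\bar G\Big),\\
\mathcal N&=\iota\big(\mathcal Q_X(w_+,w_-)+\mathcal Q_\xi(w_+,\bar Z_-)+\mathcal Q_\xi(\bar Z_+,w_-)-\mathcal D_\xi\bar G\big)\\
&\quad-\Big(\mathcal Q_{\bar X}(\xi,g)+\mathcal D_\xi g,\ \sum_i\nabla g^i\times\nabla\xi^i,\ \xi_s\cdot g,\ \Theta\xi\cdot g\Big).
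\end{aligned}
$$

The first entry of $\mathcal R$ is zero by (2.3). The other entries are, up to sign, the curl of $(\nabla\bar X)^T\bar G$ and its scalar products with $e_1$ and $(0,-z_2,z_1)$. Lemma 2.2(3) therefore gives

$$
\mathcal R=\mathcal O(\delta^3),\qquad\operatorname{supp}\mathcal R\subset\{t+|s|\le L\}.\tag{2.6}
$$

The coefficients of $\mathcal B$ are $\mathcal O(\delta^2)$ and are supported in the same set.

All these expressions are equivariant under rotation of the label $z$. We let $\Theta$ act on the entry $f_2$ as the generator of rotations of vector fields, and on everything else componentwise. With this convention $\Theta$ obeys the Leibniz rule in every term.

## 3 The weight functions and preliminary estimates

We shall choose $\tau_0\le\min(1/4,\tau_*/2)$, then $\Lambda\ge1$, and then $\delta$. Constants $C$ are independent of all three. Constants $C'$ may depend on $\tau_0$ and $\Lambda$.

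The spatial weights are

$$
\omega=(1+\delta t+\delta|s|)^4,\qquad\omega_\pm=(1+\delta|s\pm t|)^4.
$$

They satisfy $\omega_\pm\le\omega\le\omega_+\omega_-$. Let $1_\pm$ be the indicator of $\{\delta|s\pm t|\le R+1\}$. Then $\omega1_\mp\le C\omega_\pm$.

The time weights are

$$
r(t)=\frac{\delta}{(1+\delta t)^2},\qquad\tau(t)=\tau_0\,e^{-\int_0^tr}\ge\frac{\tau_0}{e},\qquad\mu_j(t)=\tau(t)^j\,e^{-\Lambda\min(\delta t,R)}.
$$

For a positive nonincreasing function $\mu(t)$, define

$$
\begin{aligned}
[g]_\mu&=\int_0^\infty\mu(t)\int\omega\,|g(t)|_s\,ds\,dt+\delta^{-\sigma/2}\sup_t\mu(t)\int\omega\,|g(t)|_s\,ds,\\
[w]^\pm_\mu&=\int(1+\delta|v|)^4\sup_t\mu(t)\,|w(t)|_{v\mp t}\,dv,\qquad\quad[\xi]^\infty_\mu=\sup_t\mu(t)\|\xi(t)\|_\infty.
\end{aligned}
$$

Set

$$\|g\|_Y=\sum_{j\ge0}\frac{[\Theta^jg]_{\mu_j}}{j!^\sigma}.$$

Define $\|\cdot\|_{Y^\pm}$ and $\|\cdot\|_{Y^\infty}$ in the same way from the other two quantities.

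Let $\mathcal L$ be the space with norm $\int(1+\delta|s|)^4|w|_s\,ds$. The Banach space $Y$ consists of the functions with finite norm for which every $\Theta^jg$ is continuous in time with values in $\mathcal L$. We use the same definition on bounded time intervals.

Two elementary bounds will be used. First,

$$|w|_s\le C\int_{|s'-s|\le1}|w|_{s'}\,ds'.$$

So $\|w\|_\infty\le C\|w\|_1$, and the integrand defining $[w]^\pm_\mu$ is bounded pointwise by $C[w]^\pm_\mu$. Second, a characteristic of one family spends a time $O(1/\delta)$ in the strip of the other. Hence

$$
[\delta\,1_\mp w]_\mu\le C[w]^\pm_\mu,\tag{3.1}
$$

where the indicator multiplies the local norm.

**Lemma 3.1.** *Let $\Box\xi=-g$, with the data of (1.7). Then*

$$
[w_\pm]^\pm_\mu\le\mu(0)\|w^0_\pm\|_{\mathcal L}+[g]_\mu,\tag{3.2}
$$

$$
\sum_\pm\|w_\pm\|_{Y^\pm}+\|\xi\|_{Y^\infty}+\|\xi_s\|_{Y^\infty}\le C(\epsilon+\|g\|_Y),\tag{3.3}
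$$

$$
\|\Theta\xi\|_{Y^\infty}\le C'(\epsilon+\delta^{-\sigma/2}\|g\|_Y).\tag{3.4}
$$

*Proof.* Since $(\partial_t\mp\partial_s)w_\pm=-g$, we have

$$
|w_\pm(t)|_s\le\tilde w_\pm(t,s):=|w^0_\pm|_{s\pm t}+\int_0^t|g(t')|_{s\pm(t-t')}\,dt'.\tag{3.5}
$$

As $\mu$ is nonincreasing and $\omega_\pm\le\omega$, this gives (3.2). Then (3.3) follows from

$$\xi_s=\tfrac12(w_+-w_-),\qquad\xi=\xi^0+\tfrac12\int_0^t(w_++w_-)\,dt'.$$

For (3.4), write $\xi=\xi^{\rm f}+\xi^g$, where $\xi^{\rm f}$ is the free solution and $\xi^g$ has zero data. Since $\tau_0\le\tau_*/2$, the $Y^\infty$ norms of $\xi^{\rm f}$, $\xi^{\rm f}_s$ and $\Theta\xi^{\rm f}$ are at most $C\epsilon$. D'Alembert's formula gives

$$
\|\xi^g(t)\|_1\le\int_0^t(t-t')\|g(t')\|_1\,dt',\qquad\|\xi^g(t)\|_\infty\le C\int_0^t\min(t-t',1)\|g(t')\|_1\,dt'.\tag{3.6}
$$

For $t'\le t$, put $\zeta=\int_{t'}^tr$. We have the three inequalities

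$$
\begin{gathered}
\mu_j(t)\le C'e^{-(j+1)\zeta}\mu_{j+1}(t'),\\
\mu_{j+1}(t')\|\Theta^{j+1}g(t')\|_1\le\delta^{\sigma/2-2}\,r(t')^2\,[\Theta^{j+1}g]_{\mu_{j+1}},\\
\min(t-t',1)\,r(t')\le\min(4\zeta,\delta)\le4\zeta^{\sigma-1}\delta^{2-\sigma}.
\end{gathered}
$$

Insert them in the second bound of (3.6), and use $r(t')\,dt'=-d\zeta$. This gives

$$
[\Theta^{j+1}\xi^g]^\infty_{\mu_j}\le C'\delta^{-\sigma/2}[\Theta^{j+1}g]_{\mu_{j+1}}\int_0^\infty\zeta^{\sigma-1}e^{-(j+1)\zeta}\,d\zeta\le\frac{C'\delta^{-\sigma/2}}{(j+1)^\sigma}[\Theta^{j+1}g]_{\mu_{j+1}}.
$$

Divide by $j!^\sigma$ and sum over $j$. ∎

The space $H^{m-1}$ is an algebra on bounded pieces of $S$. So each multilinear expression $\mathcal M$ of Section 2.4 satisfies $|\mathcal M(a,b,\dots)|_s\le C|a|_s|b|_s\cdots$. In the last two entries, $\xi_s$ and $\Theta\xi$ count as separate arguments.

**Lemma 3.2.** *For such expressions,*

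$$
\|\mathcal M(w_+,w_-)\|_Y\le C'\delta^{-\sigma/2}\|w_+\|_{Y^+}\|w_-\|_{Y^-},\qquad\|\mathcal M(\xi,g)\|_Y\le C'\|\xi\|_{Y^\infty}\|g\|_Y.
$$

*An additional factor $\nabla\xi$ costs $C'\|\xi\|_{Y^\infty}$, and a factor $\nabla\bar X$ costs a constant. Moreover,*

$$
\|\nabla\bar Z_\pm\|_{Y^\pm}+\|\bar G\|_Y\le C,\qquad\|\mathcal R\|_Y\le C\delta.\tag{3.7}
$$

*Proof.* Use the Leibniz rule together with

$$\binom jk\,j!^{-\sigma}\le k!^{-\sigma}(j-k)!^{-\sigma},\qquad\mu_j\le C'\mu_k\mu_{j-k}.$$

This reduces the product bounds to the corresponding bounds for the brackets. The second one is then immediate.

For the first, $\omega\,|w_+|_s|w_-|_s$ with its time weights is bounded by $a_+(s+t)\,a_-(s-t)$, where $a_\pm$ are the integrands defining the brackets. The space-time integral of this product is at most $\|a_+\|_{L^1}\|a_-\|_{L^1}$. Its integral at fixed time is at most $\|a_+\|_{L^1}\|a_-\|_{L^\infty}$.

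Finally, (3.7) follows from (2.2), Lemma 2.2, (2.6) and $L=R/\delta$. ∎

## 4 Weighted estimate of the pressure

**Lemma 4.1.** *Let $\Psi=\bar X(t,\cdot)$ and $\|f\|_1<\infty$. The equation $\mathcal E_\Psi\mathbf g=f$ has a unique solution $\mathbf g\in H^m(S)$. It satisfies*

$$
|\mathbf g|_s\le C\int e^{-\kappa|s-s'|}\,|f|_{s'}\,ds',\tag{4.1}
$$

*with $C,\kappa>0$ independent of $t$ and $\delta$.*

*Proof.* Uniqueness is Lemma 2.3. We first construct the solution without weights.

Put $b=(\nabla\Psi)^Tg$ and $\mathsf A=(\nabla\Psi)^{-1}(\nabla\Psi)^{-T}$. The system is

$$
\operatorname{div}(\mathsf Ab)=f_1,\qquad\operatorname{curl}b+\nabla\pi+\langle\pi\rangle e_1=f_2,
$$

with the tangential components of $b$ equal to $f_3,f_4$ on $\partial S$. Subtracting $f_3e_1+f_4(0,-z_2,z_1)$ from $b$, we may assume $f_3=f_4=0$.

Let $\nu$ be the normal to $\partial S$. We solve

$$
\Delta U=f_2-\langle f_2^1\rangle e_1,\qquad\langle U^1\rangle=0,\qquad U\cdot\nu=0,\quad\nu\times\operatorname{curl}U=0\ \text{ on }\partial S.
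$$

Write $U=(U^1,U')$. For fields with $U\cdot\nu=0$, the associated quadratic form is

$$
\int|\operatorname{div}U|^2+|\operatorname{curl}U|^2=\int|U_s|^2+|\nabla_zU^1|^2+|\operatorname{div}_zU'|^2+|\operatorname{curl}_zU'|^2.
$$

It is coercive on $H^1$ when $\langle U^1\rangle=0$, because $D$ is simply connected. The Lax–Milgram theorem gives a weak solution.

These are the absolute boundary conditions for the Hodge Laplacian. They form a regular elliptic problem, so weak solutions gain two derivatives locally up to the boundary [21, Chapter 5, §9]. Summing the local estimates along the axis gives $\|U\|_{H^{m+1}}\le C\|f_2\|_{H^{m-1}}$.

Let $\pi_0\in H^m(\mathbb R)$ solve $\pi_0'+\pi_0=\langle f_2^1\rangle$. Set

$$b_0=-\operatorname{curl}U,\qquad\pi=\operatorname{div}U+\pi_0.$$

Since $\langle\operatorname{div}U\rangle=0$, this pair satisfies the curl equation and the boundary conditions. Finally put $b=b_0+\nabla q$, where $q\in H^{m+1}\cap H^1_0$ solves

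$$\operatorname{div}(\mathsf A\nabla q)=f_1-\operatorname{div}(\mathsf Ab_0).$$

Let $\|f\|$ denote the norm in $H^{m-1}\times H^{m-1}\times H^m\times H^m$. We have proved

$$
\|\mathbf g\|_{H^m}\le C\|f\|.\tag{4.2}
$$

The constant is uniform by Lemma 2.2(1).

Now fix $s_0$ and put $\rho(s)=\exp\big(-\kappa\sqrt{1+(s-s_0)^2}\big)$. The difference $\mathcal E_\Psi(\rho\mathbf g)-\rho f$ is of order zero in $\mathbf g$ and carries the factor $\rho'$. Its norm is at most $C\kappa\|\rho\mathbf g\|_{H^m}$. For small $\kappa$, (4.2) gives

$$
|\mathbf g|_{s_0}\le C\|\rho\mathbf g\|_{H^m}\le C\|\rho f\|\le C\int\rho(s')|f|_{s'}\,ds'.\qquad∎
$$

## 5 Weighted estimate of the plasma

### 5.1 The linear problem

We first regard $f\in Y$ in (2.5) as given. By Lemma 4.1, (2.5) is then a linear Volterra equation for $\mathbf g$, with a locally bounded kernel on $\mathcal L$. It has a unique solution in $C([0,\infty);\mathcal L)$.

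**Lemma 5.1.** *For small $\delta$ and every positive nonincreasing $\mu$,*

$$
[\mathbf g]_\mu\le C\Big(\mu(0)\sum_\pm\|w_\pm^0\|_{\mathcal L}+[f]_\mu\Big),
$$

*with $C$ independent of $\mu$.*

*Proof.* Let $\chi(x)=\max(-R-1,\min(x,R+1))$. The ghost weight is

$$
\phi=\exp\big(K\chi(\delta(s-t))-K\chi(\delta(s+t))\big),
$$

with $K$ to be chosen. It satisfies

$$
(\partial_t\mp\partial_s)\phi=-2K\delta\,1_\mp\phi,\qquad|\partial_s\log(\phi\omega)|\le(2K+4)\delta.
$$

With $\tilde w_\pm$ as in (3.5), put

$$
E(t)=\sum_\pm\int\phi\,\omega_\pm\tilde w_\pm\,ds,\qquad I(t)=\delta\sum_\pm\int1_\mp\,\phi\,\omega_\pm\tilde w_\pm\,ds.
$$

We have $(\partial_t\mp\partial_s)\tilde w_\pm=|g|_s$ and $(\partial_t\mp\partial_s)\omega_\pm=0$. Therefore

$$
E'+2KI\le2\int\phi\,\omega\,|g|_s\,ds.\tag{5.1}
$$

By Lemma 2.2(2), the local norm of the right side of the elliptic equation in (2.5) is at most

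$$C\delta\,(1_-\tilde w_++1_+\tilde w_-)+|f|_s.$$

If $(2K+4)\delta\le\kappa/2$, the weight $\phi\omega$ passes through the kernel in (4.1). Using $\omega1_\mp\le C\omega_\pm$, we obtain

$$
\int\phi\,\omega\,|\mathbf g|_s\,ds\le C_1I+C_1\int\phi\,\omega\,|f|_s\,ds.\tag{5.2}
$$

The constant $C_1$ does not depend on $K$.

Fix $K=C_1+1$, and then take $\delta$ small. Now $\phi$ lies between two positive constants, and (5.1)–(5.2) give

$$E'+2I\le C\int\omega|f|_s\,ds.$$

Since $\mu$ is nonincreasing,

$$
\sup_t\mu E+\int_0^\infty\mu I\,dt\le C\big(\mu(0)E(0)+[f]_\mu\big).
$$

Inserting this in (5.2) bounds the integral part of $[\mathbf g]_\mu$. The supremum part follows from (5.2), $I\le\delta E$ and $\delta^{1-\sigma/2}\le1$. ∎

**Lemma 5.2.** *If $\tau_0$ is small enough, then $\|\mathbf g\|_Y\le C(\epsilon+\|f\|_Y)$ for every $\Lambda$.*

*Proof.* On bounded time intervals, the solution of the Volterra equation depends smoothly on its coefficients and data. Rotating the labels shows that we may apply $\Theta^j$.

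The function $\Theta^j\mathbf g$ solves (2.5) with data $\Theta^jw^0_\pm$ and source $\Theta^jf+f_{(j)}$. Here $f_{(j)}$ collects the terms in which $\Theta$ falls on the background at least once. By Cauchy's estimate in the angle, as in (2.2),

$$
|f_{(j)}|_s\le C\sum_{k=1}^j\binom jk2^kk!\Big(|\Theta^{j-k}\mathbf g|_s+\delta\sum_\pm1_\mp|\Theta^{j-k}w_\pm|_s\Big).
$$

Let $a_J=\sum_{j\le J}j!^{-\sigma}[\Theta^j\mathbf g]_{\mu_j}$. Use $\mu_j\le\tau_0^k\mu_{j-k}$, the bounds (3.1) and (3.2), and Lemma 5.1. This gives

$$
a_J\le C(\epsilon+\|f\|_Y)+C\sum_{k\ge1}(2\tau_0)^k\,(\epsilon+a_{J-1}).
$$

By induction every $a_J$ is finite. Fix $\tau_0$ so small that the last term can be absorbed, and let $J\to\infty$. ∎

### 5.2 The remaining terms

The term $\mathcal B\xi$ contains the Taylor coefficient of the model tube. The hypothesis $\sigma<2$ makes it small.

**Lemma 5.3.** *If $\Box\xi=-g$, then*

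$$
\|\mathcal B\xi\|_Y\le C\epsilon+C\big(\tau_0^{-1}\Lambda^{\sigma-2}+\delta\big)\|g\|_Y.
$$

*Proof.* Let $1_0$ be the indicator of $\{t\le L,\ |s|\le L+1\}$. On this set $\omega\le C$. By (2.2), the Leibniz rule and $\mu_j\le\tau_0^k\mu_{j-k}$, it suffices to estimate $\delta^21_0\xi$, $\delta^21_0\xi_s$ and $\delta^21_0\Theta\xi$ in $Y$.

The free part $\xi^{\rm f}$ contributes at most

$$C\delta^2(L^2+\delta^{-\sigma/2}L)\,\epsilon\le C\epsilon.$$

Since $\|\xi^g_s(t)\|_1\le\int_0^t\|g\|_1\,dt'$, the term $\xi^g_s$ contributes at most $C\delta\|g\|_Y$.

For the other two terms, put $c_0=(1+R)^{-2}$. When $t'\le t\le L$,

$$
\mu_j(t)\le e^{-(c_0j+\Lambda)\delta(t-t')}\mu_j(t'),\qquad\mu_j\le e\,\tau_0^{-1}\mu_{j+1}.
$$

The kernel $\delta^2t\,e^{-(c_0j+\Lambda)\delta t}$ has integral $(c_0j+\Lambda)^{-2}$. Convolution with it has at most this norm on both $L^1_t$ and $L^\infty_t$. By the first bound in (3.6), $\xi^g$ contributes at most $C\Lambda^{-2}\|g\|_Y$, and

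$$
\frac{[\delta^21_0\Theta^{j+1}\xi^g]_{\mu_j}}{j!^\sigma}\le\frac{C\,(j+1)^\sigma}{\tau_0\,(c_0j+\Lambda)^2}\cdot\frac{[\Theta^{j+1}g]_{\mu_{j+1}}}{(j+1)!^\sigma}.
$$

Since $(c_0j+\Lambda)^2\ge(c_0(j+1))^\sigma\Lambda^{2-\sigma}$, summing over $j$ proves the lemma. ∎

**Lemma 5.4.** *If $a:=\epsilon+\|\mathbf g\|_Y\le\delta^{\sigma/2}$, then*

$$\|\mathcal N\|_Y\le C'\delta^{-\sigma/2}a^2.$$

*Suppose two choices of data and of $\mathbf g$ obey this bound on $a$, and that their difference has size $a'$ in the same norms. Then the two values of $\mathcal N$ differ by at most $C'\delta^{-\sigma/2}aa'$, with $a$ the larger of the two sizes.*

*Proof.* Apply Lemma 3.2 to the terms of $\mathcal N$.

- By (3.3) and (3.7), the three terms containing $w_\pm$ are bounded by $C'\delta^{-\sigma/2}a^2$.
- By (3.3) and (3.4), the term $\Theta\xi\cdot g$ has the same bound.
- By (3.3) and (3.7), every other term is bounded by $C'a^2$.

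The difference estimate follows from multilinearity. ∎

### 5.3 Proof of Theorem 1.1

Fix $\tau_0$ by Lemma 5.2. Given $\mathbf g\in Y$, solve $\Box\xi=-g$ with the prescribed data and form $f=\mathcal R+\mathcal B\xi+\mathcal N$. Let $\mathcal T\mathbf g$ be the solution of the linear problem (2.5) with this source and the same data.

Choose $\Lambda$ large and then $\delta$ small. Lemmas 5.2–5.4 and (3.7) give

$$
\|\mathcal T\mathbf g\|_Y\le C_0(\epsilon+\delta)+\tfrac14\|\mathbf g\|_Y+C'\delta^{-\sigma/2}(\epsilon+\|\mathbf g\|_Y)^2,
$$

together with the corresponding bound for differences. We also have

$$\delta^{-\sigma/2}(\epsilon+\delta)\le\epsilon_0+\delta_0^{1-\sigma/2}.$$

So for small $\epsilon_0$ and $\delta_0$, the map $\mathcal T$ is a contraction on the ball of radius $4C_0(\epsilon+\delta)$. Its fixed point has norm at most $2C_0(\epsilon+\delta)$ and is Lipschitz in the data. It solves (2.4), and hence (1.3).

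The first bound in (1.8) follows from (3.3). For the second, $\|\bar G(t)\|_1\le C\delta$, and $\bar G$ vanishes for $t>L$. Moreover,

$$
\|g(t)\|_1\le C'\delta^{\sigma/2}(\epsilon+\delta)(1+\delta t)^{-4}\le C'\delta(1+\delta t)^{-4}.
$$

Since $(\partial_t\mp\partial_s)Z_\pm=-G$ is integrable in time, the profiles converge.

For uniqueness, let $\tilde{\mathbf g}\in Y$ come from another solution with the same data on a bounded time interval. Lemma 2.3 gives $\tilde{\mathbf g}(0)=\mathbf g(0)$. By dominated convergence, the $Y$ norm of $\tilde{\mathbf g}$ on $[0,t]$ is continuous in $t$.

All our estimates hold on $[0,t]$. So as long as this norm is at most $4C_0(\epsilon+\delta)$, we have $\tilde{\mathbf g}=\mathbf g$, and the norm is in fact at most $2C_0(\epsilon+\delta)$. By continuity, $\tilde{\mathbf g}=\mathbf g$ on the whole interval. ∎

## 6 Estimate for the free surface

We prove Theorem 1.2 by comparing chords of the string with chords of the tube.

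**Step 1: the string.** Consider the inequality

$$
|\gamma(T,\Sigma)-\gamma(T,\Sigma')|\ge k\,|\Sigma-\Sigma'|.\tag{6.1}
$$

It holds with a uniform $k>0$ in each of three cases.

- The points satisfy $|\Sigma-\Sigma'|\ge K_0$, for a large constant $K_0$. Indeed, $\gamma-\Sigma e_1$ is bounded by d'Alembert's formula.
- The difference $|\Sigma-\Sigma'|$ is small. Indeed, $n$ is Lipschitz and $|n|$ is bounded below.
- Both points lie on the same straight end $\pm\Sigma\ge R+T$.

On a bounded time interval, the remaining triples $(T,\Sigma,\Sigma')$ lie in a compact set away from the diagonal. Hence $T_*>0$, and $\gamma(T_*,\cdot)$ has a double point if $T_*<\infty$. For each finite $T'<T_*$, (6.1) holds for all pairs and all $T\le T'$, with some $k>0$.

Suppose that $T_*=\infty$. For $T\ge R+K_0$, an interval of length at most $K_0$ meets at most one of the strips $|\Sigma\pm T|\le R$. Its chord is therefore also a chord at time $R+K_0$, with the same parameter length. So one constant $k$ works for all $T\ge0$.

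**Step 2: the tube.** By (1.8) and the embedding $H^m\subset C^1$,

$$
X=\delta^{-1}\gamma+Mz+o(1),\qquad\nabla X=F+o(1).\tag{6.2}
$$

Here $o(1)\to0$ as $\delta\to0$, uniformly in $t$, $y$ and the admissible data.

Suppose that (6.1) holds at $(\delta t,\delta s,\delta s')$. Then

$$|X(t,y)-X(t,y')|\ge k|s-s'|-C.$$

This is at least $k|s-s'|/2$ once $|s-s'|\ge2C/k$.

If $|s-s'|$ is bounded by any fixed constant, then $\nabla X=F(\delta t,\delta s)+o(1)$ on the segment from $y$ to $y'$. In that case $|X(t,y)-X(t,y')|\ge c|y-y'|$ for small $\delta$, whether or not (6.1) holds.

Thus $X(t,\cdot)$ is bi-Lipschitz at every time at which (6.1) holds for all pairs. With Step 1, this proves part 1. It also shows that, for each $T'<T_*$ and all small $\delta$, the map $X(t,\cdot)$ is an embedding for $\delta t\le T'$.

**Step 3: the splash.** Let $T_*<\infty$ and $\gamma(T_*,\Sigma_1)=\gamma(T_*,\Sigma_2)$ with $\Sigma_1\ne\Sigma_2$. Consider the disjoint balls of radius $1/2$ centred at $y_i=(\Sigma_i/\delta,0)$. By (6.2), on the $i$-th ball at time $T_*/\delta$,

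$$
X=\delta^{-1}\gamma(T_*,\Sigma_i)+F(T_*,\Sigma_i)(y-y_i)+o(1)\qquad\text{in }C^1.
$$

Both images contain the point $\delta^{-1}\gamma(T_*,\Sigma_1)$. So $X(T_*/\delta,\cdot)$ is not injective.

By Steps 1 and 2, the pairs $y\ne y'$ with $X(t,y)=X(t,y')$ and $t\le T_*/\delta$ lie in a compact set and satisfy $|s-s'|\ge1$. Hence there is a first time $t_\delta\le T_*/\delta$ at which injectivity fails. Step 2 gives $\delta t_\delta\to T_*$.

Suppose that one point $y$ of a colliding pair $y,y'$ at time $t_\delta$ were interior. For $t$ slightly smaller than $t_\delta$, the image of a small neighbourhood of $y$ would still contain $X(t,y')$. This contradicts the definition of $t_\delta$. So both points lie on $\partial S$. ∎

## 7 Two-dimensional solutions

We prove Theorem 1.7. The unknown $\pi$ and the operator $\Theta$ are now absent. We require $G^2=0$ on the wall and set

$$
\mathcal E_XG=\big(\mathcal D_XG,\ \operatorname{curl}((\nabla X)^TG),\ X_s\cdot G\big),
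$$

with the last entry imposed on $z=0$. As in Section 2.3, system (2.4) preserves $\det\nabla X=1$. It also preserves the wall condition, since $\Box X^2=0$ on the wall. The field $(\nabla X)^TG$ is the gradient of a function that vanishes on $z=0$.

**The pressure.** In the notation of Lemma 4.1, the condition $g^2=0$ on the wall means $(\mathsf Ab)\cdot e_2=0$. After subtracting $f_3e_1$ from $b$, take $b_0=\nabla^\perp\psi$, where

$$\Delta\psi=f_2,\qquad\psi_z|_{z=0}=0,\qquad\psi|_{z=-1}=0.$$

Add $\nabla q$, with $q=0$ on $z=0$, chosen so that the divergence equation and the wall condition hold. Both scalar problems are coercive by Poincaré's inequality. This gives existence, uniqueness and (4.2). The bound (4.1) follows as before.

**The background.** Clearly $\det\nabla\bar X=1$, the map $\bar X(t,\cdot)$ is uniformly bi-Lipschitz, and Lemma 2.2(2) holds. Moreover,

$$
\bar G=\big(0,\ -\delta^2(1+z)\,\partial_+\partial_-(1/\gamma_\Sigma)\big).
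$$

This vanishes on the wall and is supported in $t+|s|\le L$. The first component of $(\nabla\bar X)^T\bar G$ is $\mathcal O(\delta^3)$, and so is the $s$-derivative of its second component. Hence (2.6) holds.

**The iteration.** In the norms of Section 3, keep only the term $j=0$, and replace all spatial weights and the factor $\delta^{-\sigma/2}$ by $1$. The proofs of (3.1)–(3.3), Lemma 3.2 and Lemma 5.1 are unchanged.

No term contains $\Theta\xi$, so (3.4) is not needed. The proofs of Lemmas 5.3 and 5.4 give

$$
\|\mathcal B\xi\|_Y\le C\epsilon+C(\Lambda^{-2}+\delta)\|g\|_Y,\qquad\|\mathcal N\|_Y\le C'(\epsilon+\|g\|_Y)^2.
$$

The contraction of Section 5.3 therefore works whenever $\epsilon+\delta$ is small. It yields the first bound in (1.8).

Since $\nabla\xi$ is uniformly small, $X(t,\cdot)$ is bi-Lipschitz and $\partial_zX^2>0$. So the plasma remains an embedded layer above the wall for all time. ∎
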